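\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\F{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\II{\mathbb{I}}
\def\DD{\mathbb{D}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\sX{{\mathsf X}}
\def\sY{{\mathsf Y}}
\def\sZ{{\mathsf Z}}
\def\vb{{\mathbf b}}
\def\vy{{\mathbf y}}
\def\eps{\varepsilon}
\def\mand{\qquad \mbox{and} \qquad}
\def\ep{{\mathbf{\,e}}_p}

\begin{document}

\title[Very small subgroups and very short intervals]{Exponential sums over very small multiplicative subgroups and very short intervals in prime fields}
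\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH\subseteq\F_p^*$ be a subgroup, or a geometric progression, with $H\ge\exp((\log p)^{1/2+\eps})$ elements, and let $\cN$ be any interval of $N\ge\exp((\log\log p)^{C(\eps)})$ consecutive residues. We prove that
$$
\max_{(a,p)=1}\ \sum_{n\in\cN}\left|\sum_{x\in\cH}\exp(2\pi i\, anx/p)\right|=o(NH).
$$
The estimate of Bourgain (2009) gives this when $H\ge p^{C/\log\log p}$. We also bound the higher additive energies of $\cH$ with a saving that is linear, rather than logarithmic, in the number of summands.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a large prime, $\ep(z)=\exp(2\pi iz/p)$, and
$$
\cH=\{g,g^2,\ldots,g^H\},
$$
where $g\in\F_p^*$ has multiplicative order at least $H$. Every subgroup of $\F_p^*$ is of this form. For an interval $\cN$ of $N\le p$ consecutive integers we put
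$$
S_a(\cH)=\sum_{x\in\cH}\ep(ax)\mand S_a(\cN,\cH)=\sum_{n\in\cN}|S_{an}(\cH)|.
$$

The basic question about these sums is how small $H$ can be before cancellation is lost. For subgroups, a conjecture of Montgomery, Vaughan and Wooley~\cite{MVW} predicts cancellation whenever $H/\log p\to\infty$. The classical bound needs $H>p^{1/2}$, and Stepanov's method reaches $H>p^{1/4+\eps}$, see~\cite{HBK,K2}. Bourgain, Glibichuk and Konyagin~\cite{BGK} reached $H>p^\eps$, and Bourgain~\cite{B1} extended this to
\begin{equation}\label{eq:Bour}
\log H\ge C\,\frac{\log p}{\log\log p}.
\end{equation}
Explicit savings at $H\sim p^{1/4}$ were found by Bourgain and Garaev~\cite{BG} and by Di Benedetto, Garaev, Garcia, Gonzalez-Sanchez, Shparlinski and Trujillo~\cite{DB}. The double sums $S_a(\cN,\cH)$ control the distribution of the cosets of $\cH$ in intervals, and are studied in~\cite{B2,DB,Ga,SY}. For very short intervals we know of no published bound that goes beyond~\eqref{eq:Bour}.

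Closely related is the number $T_m(\cH)$ of solutions of
$$
h_1+\cdots+h_m=h_{m+1}+\cdots+h_{2m},\qquad h_1,\ldots,h_{2m}\in\cH,
$$
see~\cite{HBK,K2,MRSS,Sh}. Sum-product and incidence estimates gain a fixed power of $H$ each time $m$ is doubled. Accordingly, the bound of Shkredov~\cite{Sh} saves about $H^{c\log m}$ over the trivial $H^{2m}$, and a loss of the same exponential type is behind~\eqref{eq:Bour}. Inserting the Szemer\'edi--Trotter theorem for $\F_p$, recently proved by Lewko~\cite{Le} and by Miao and Xie~\cite{MX}, into such an iteration can only change the constants.

Here we use an entropy argument that involves no incidence bounds. It gives a saving in $T_m(\cH)$ that is linear in $m$. For the double sums it replaces~\eqref{eq:Bour} with
\begin{equation}\label{eq:range}
\log H\ge(\log p)^{1/2+\eps},
\end{equation}
even when $\log N$ is only a power of $\log\log p$. Thus, in the range~\eqref{eq:range}, almost all of the sums $S_{an}(\cH)$ with $n$ in any such interval are $o(H)$. We do not prove this for every individual sum. The short average over $n$ is essential to our proof, and removing it is left open.

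The exponent $1/2$ is also the limit of the classical approach through the inequality
$$
|S_a(\cH)|\le H\left(p\,T_m(\cH)^2H^{-4m}\right)^{1/(2m^2)}.
$$
Indeed, since $T_m(\cH)\ge\max\{H^m,H^{2m}/p\}$, the right hand side is never smaller than $H\exp(-2(\log H)^2/\log p)$.

\section{Notation}

We write
$$
L=\log p\mand\Lambda=\log\log p.
$$
The constants implied by $O$, $\ll$ and $\gg$ are absolute. The prime $p$ is always large in terms of the fixed parameters $\eps\in(0,1)$ and $A$, and $o(1)$ refers to $p\to\infty$.

Random variables take finitely many values. We denote Shannon entropy by $\HH$, mutual information by $\II$ and relative entropy by $\DD$. The chain rule, submodularity and data processing are used without comment.

\section{Our results}

Our main result is the following.

\begin{theorem}\label{thm:S}
For every $\eps>0$ there is $C=C(\eps)$ such that
$$
\max_{(a,p)=1}S_a(\cN,\cH)\le 3NH\Delta,
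$$
where
$$
\Delta=\max\left\{N^{-1/(\log\log p)^{C}},\ H^{-1/(\log p)^{1/2+\eps}}\right\}.
$$
\end{theorem}

In particular, taking $\eps/2$ in place of $\eps$, we get $S_a(\cN,\cH)=o(NH)$ under~\eqref{eq:range} as soon as $\log N\ge(\log\log p)^{C+1}$. In this range the dilates of $\cH$ cannot cluster.

\begin{corollary}\label{cor:int}
If $\gcd(a,p)=1$, then any interval of length $p/N$ contains $O(H\Delta)$ of the residues $ax$ with $x\in\cH$.
\end{corollary}

Next we bound the additive energies, uniformly in $m$.

\begin{theorem}\label{thm:T}
For every $\eps>0$ there is $C=C(\eps)$ such that, if $\log H\ge(\log p)^\eps$, then for all $m\ge1$ we have
$$
T_m(\cH)\le H^{2m}\max\left\{H^{-m/(\log p)^\eps},\ p^{-1/(\log\log p)^C}\right\}.
$$
\end{theorem}

For comparison, one always has $T_m(\cH)\ge H^{2m}\max\{H^{-m},p^{-1}\}$. Both theorems are derived from an expansion property of geometric progressions.

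\begin{theorem}\label{thm:core}
For every $\eps>0$ and $A\ge1$ there is $C=C(\eps,A)$ with the following property. Put $\delta=\Lambda^{-A}$ and $J=\lceil\Lambda^C\rceil$, and let $\kappa\ge1$. Suppose that $R\in\{1,\ldots,H\}$ and $Y\in\F_p$ are random variables, not necessarily independent, such that $\HH(Y)\le(1-\delta)L$ and
$$
\HH\left(R\mid Y+bg^R\right)\ge\log H-\kappa,\qquad b=0,1,\ldots,2^J.
$$
Then $\kappa>L^{-\eps}\log H$.
\end{theorem}

The proof of Theorem~\ref{thm:core} runs as follows. If $\kappa$ is small, random integer combinations of copies of $Y$ produce a random approximate additive subgroup. A sampling argument turns it into one that is almost invariant under many powers of $g$. Dobrowolski's theorem then shows that such an object is essentially $\{0\}$ or $\F_p$, and both cases are excluded by the construction.

\section{Tools}

\subsection{Entropy}
For independent $X,Y,Z\in\F_p$ we have
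\begin{align}
\HH(X+Y+Z)+\HH(Y)&\le\HH(X+Y)+\HH(Y+Z),\label{eq:KV}\\
\HH(X+Y)&\le3\HH(X-Y)-\HH(X)-\HH(Y).\label{eq:sumdiff}
\end{align}
These are due to Kaimanovich and Vershik~\cite{KV} and to Tao~\cite{Tao}, respectively. If $Y_1,\ldots,Y_k$ are conditionally independent given $R$, then
\begin{equation}\label{eq:MI}
\II(R;Y_1,\ldots,Y_k)\le\II(R;Y_1)+\cdots+\II(R;Y_k).
\end{equation}
Fano's inequality gives $\HH(X\mid Y)\le2$ for $X,Y\in\F_p$ with $\PP(X\ne Y)\le1/L$. We also use the transportation inequality of Marton~\cite{Ma}.

\begin{lemma}\label{lem:Marton}
Let $\Omega$ be a finite set, and let $P$ and $\nu$ be probability measures on $\Omega^k$ and $\Omega$. There is a coupling of $P$ and $\nu^{\otimes k}$ in which the expected number of differing coordinates is at most $\left(k\,\DD(P\,\|\,\nu^{\otimes k})/2\right)^{1/2}$.
\end{lemma}

\begin{lemma}\label{lem:ent}
{\rm(i)} Let $X$ lie in a set of $M$ elements, with $\HH(X\mid W)\ge\log M-\kappa$. If $X$ belongs to a subset $\cA(W)$ with probability at least $1/2$, then $|\cA(w)|\ge\frac14e^{-2\kappa}M$ for some $w$.

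{\rm(ii)} Let $(R_t,W_t)$, $1\le t\le n$, be independent pairs with $R_t\in\{1,\ldots,H\}$ and $\HH(R_t\mid W_t)\ge\log H-\kappa$, where $\kappa\ge1$. Then
$$
\HH\left(R_1\mid(R_t-R_1,W_t)_{t\le n}\right)\ge\log H-2n\kappa.
$$
\end{lemma}

\begin{proof}
For (i), note that $\HH(X\mid W)\le\log2+\frac12\log\max_w|\cA(w)|+\frac12\log M$. In (ii), the tuple $(R_t)$ has entropy at least $n(\log H-\kappa)$ given $(W_t)$, while the tuple of differences has entropy at most $(n-1)\log(2H)$.
\end{proof}

\subsection{Two arithmetic lemmas}

\begin{lemma}\label{lem:dyadic}
Let $\cR$ be a subset of density at least $\alpha$ in an interval of $M$ integers. Then at least $(\alpha/4)^JM$ integers $0\le r<M$ satisfy $2^jr\in\cR-\cR$ for all $0\le j<J$.
\end{lemma}

\begin{proof}
We may take the interval to be $[1,M]$. Choose integers $t_j\in(-M,M]$ independently and uniformly. Each integer $0\le x<2^{-J}M$ satisfies $2^jx+t_j\in\cR$ for all $j<J$ with probability at least $(\alpha/2)^J$. For some choice of the $t_j$ there are therefore at least $(\alpha/4)^JM$ such $x$. We subtract the least of them from each.
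\end{proof}

Put $Q=\lceil L^4\rceil$. The next lemma is a crude form of an argument of Konyagin~\cite{K1}. It uses a consequence of Dobrowolski's theorem~\cite{Do}: a nonzero algebraic number $\alpha$ of degree $e$ that is not a root of unity has absolute logarithmic height $\operatorname{ht}(\alpha)\gg e^{-2}$.

\begin{lemma}\label{lem:orbit}
If $u,z\in\F_p^*$ and the order of $u$ exceeds $Q$, then $|1-\ep(zu^j)|\ge1/L$ for some $0\le j\le Q$.
\end{lemma}

\begin{proof}
Otherwise there are integers $z_j\equiv zu^j\pmod p$ with $|z_j|<p/(4L)$ for $0\le j\le Q$. Let $n=\lfloor\log_2p\rfloor$. By the pigeonhole principle, $P(u)=0$ for some nonzero polynomial $P$ of degree at most $n$ with coefficients $0,\pm1$. Let polynomials act on finite sequences through the shift. The terms of $P\cdot(z_j)$ are multiples of $p$ of absolute value less than $p$, so they vanish.

Apply the monic irreducible factors of $P$ to $(z_j)$ one at a time, starting with those that do not vanish at $u$ modulo $p$. These leave every term nonzero modulo $p$. Hence we arrive at a nonzero integer sequence $(z'_j)$ that is annihilated by an irreducible factor $P_1$ with $P_1(u)=0$ in $\F_p$. Divisors of $P$ have coefficients at most $2^n(n+1)$, so $|z'_j|\le p^{O(1)}$. Since the order of $u$ exceeds $2n^2$, a root $\alpha$ of $P_1$ is neither zero nor a root of unity.

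Write $P_1(x)/(x-\alpha)=\sum_bc_bx^b$ and $\gamma_j=\sum_bc_bz'_{j+b}$. Then $\gamma_{j+1}=\alpha\gamma_j$. The $c_b$ are linearly independent over $\mathbb Q$, so the $\gamma_j$ are nonzero. Each $\gamma_j$ is a polynomial in $\alpha$ of degree less than $n$ with integer coefficients of size $p^{O(1)}$. From $\alpha^{Q-n}=\gamma_{Q-n}/\gamma_0$ we get
$$
(Q-n)\operatorname{ht}(\alpha)\le2n\operatorname{ht}(\alpha)+O(L).
$$
Thus $\operatorname{ht}(\alpha)\ll L^{-3}$, contrary to Dobrowolski's theorem.
\end{proof}

\subsection{From small doubling to slow growth}

A \emph{source} $\sX=(X\mid W)$ is a random variable $X\in\F_p$ together with side information $W$. With independent copies $(X_i,W_i)$, put
$$
f_k(\sX)=\HH(X_1+\cdots+X_k\mid W_1,\ldots,W_k),\qquad h=f_1,\qquad d=f_2-f_1.
$$
By~\eqref{eq:KV}, $f_k$ is concave in $k$. For two sources, taken independent, put $\iota(\sX,\sY)=h(\sX+\sY)-h(\sY)\ge0$, where the sum carries the side information of both. Again by~\eqref{eq:KV},
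\begin{equation}\label{eq:tri}
\iota(\sX,\sZ)\le\iota(\sX,\sY)+\iota(\sY,\sZ).
\end{equation}
We use the polarization operations of Ar\i kan~\cite{Ar}:
$$
\sX^+=(X_1+X_2\mid W_1,W_2),\qquad\sX^-=(X_1\mid X_1+X_2,W_1,W_2).
$$
They satisfy $h(\sX^\pm)=h(\sX)\pm d(\sX)$ and $\iota(\sX,\sX^\pm)\le2d(\sX)$. Moreover
\begin{equation}\label{eq:fibre}
f_k(\sX^+)+f_k(\sX^-)\le2f_k(\sX),
\end{equation}
which is a form of the fibring inequality of Gowers, Green, Manners and Tao~\cite{GGMT}. To see~\eqref{eq:fibre}, let $S=\sum X_i$ and $S'=\sum X_i'$ be independent $k$-fold sums. Given the side information, $\HH(S,S')=\HH(S+S')+\HH(S\mid S+S')$, and conditioning on all the $X_i+X_i'$ can only decrease the last term.

The next lemma is close in spirit to the entropy iteration of Raghavan~\cite{Ra}. For us it matters that only the operations $\pm$ are used, since they commute with dilations.

\begin{lemma}\label{lem:polar}
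Let $J\ge1$ be an integer and $D\ge\max\{1,d(\sX)\}$. There is a source $\sY=(Y\mid W)$, obtained from $\sX$ by at most $2J^3$ operations $\pm$, with
$$
|h(\sY)-h(\sX)|+\iota(\sX,\sY)\ll J^3D
$$
and with the following property. Let $Y,Y'$ be conditionally independent copies given $W$, and put
$$
\phi(\xi)=\EE\ep(\xi(Y-Y')),\qquad\Xi=\{\xi\in\F_p:\ \phi(\xi)\ge1-2^{1-J}L\}.
$$
Then $\log(p/|\Xi|)\le h(\sX)+O(J^3D)$.
\end{lemma}

\begin{proof}
For any source $\sZ$ and $1\le j\le J$ define
$$
e_j(\sZ)=D+f_{2^j}(\sZ)-h(\sZ),\qquad x_j(\sZ)=\frac{e_j(\sZ^+)}{e_j(\sZ)}-1.
$$
By~\eqref{eq:fibre} we have $0<e_j(\sZ^-)\le(1-x_j)e_j(\sZ)$. Hence
\begin{equation}\label{eq:pot}
\log e_j(\sZ^+)+\log e_j(\sZ^-)\le2\log e_j(\sZ)-x_j(\sZ)^2.
\end{equation}
Let $\sX_0=\sX$ and $\sX_{n+1}=\sX_n^\pm$, with independent uniform signs. The nonnegative quantity $\sum_j\log(e_j/D)$ starts at no more than $J^2$, because $e_j(\sX)\le2^jD$. So~\eqref{eq:pot} gives some $n<2J^3$ with $\EE\sum_jx_j(\sX_n)^2\le1/J$. Also $\EE\,d(\sX_i)\le D$ for all $i$, by~\eqref{eq:fibre}. By Markov's inequality we can fix the signs so that $\sY=\sX_n$ satisfies
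$$
\sum_jx_j(\sY)^2\le\frac4J,\qquad d(\sY)\le4D,\qquad\sum_{i<n}d(\sX_i)\le8J^3D.
$$
The last bound and~\eqref{eq:tri} give the first assertion.

For $\sY$ we have $e_{j+1}=(1+x_j)e_j+d$ and $\sum_j|x_j|\le2$. Therefore $e_J\ll JD$, and
$$
s:=f_{2^J}(\sY)\le h(\sX)+O(J^3D).
$$
A distribution of entropy $s'$ has collision probability at least $e^{-s'}$. Parseval's identity, averaged over the side information, and Jensen's inequality thus give $\sum_\xi\phi(\xi)^{2^J}\ge pe^{-s}\ge1$. As $0\le\phi\le1$, the $\xi\notin\Xi$ contribute at most $1/p$, and so $|\Xi|\ge pe^{-s}/2$.
\end{proof}

We draw two consequences. A \emph{chain} is a sequence $\cV=(\cV_i)_{i\ge0}$ of symmetric subsets of $\F_p$ containing $0$, with $\cV_i+\cV_i\subseteq\cV_{i+1}$. In the next two lemmas $X'$ is an independent copy of $X\in\F_p$.

\begin{lemma}\label{lem:chain}
Let $D=1+\HH(X-X')-\HH(X)$ and let $J\ge\Lambda$ be an integer. There are a chain $\cT$ and a random variable $Z$, independent of $X$, such that any two values of $Z$ differ by an element of $\cT_0$, and
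$$
\log|\cT_J|\le\HH(X)+O(J^3D),\qquad\HH(X+Z)-\HH(Z)\ll J^3D.
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:sumdiff} we may apply Lemma~\ref{lem:polar} to $X$ with parameters $10J$ and $3D$. Put
$$
\|x\|^2=\frac1{|\Xi|}\sum_{\xi\in\Xi}|1-\ep(\xi x)|^2,\qquad\cT_i=\{x:\ \|x\|\le2^{i-J}\}.
$$
This is a chain, since $\|\cdot\|$ is subadditive, and $|\cT_J|\le4p/|\Xi|$ by Parseval's identity. We have $\EE\|Y-Y'\|^2\le4L2^{-10J}$. By Markov's inequality we can fix $W=w$ and $Y'=y'$ so that the conditioned variable $Y_w$ satisfies
$$
\HH(X+Y_w)-\HH(Y_w)\ll J^3D,\qquad\EE\|Y_w-y'\|^2\le12L2^{-10J}.
$$
Let $Z=Y_w$ if $\|Y_w-y'\|\le2^{-J-1}$, and $Z=y'$ otherwise. Then $\PP(Z\ne Y_w)\le48L2^{-8J}\le1/L$, and Fano's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $u\in\F_p^*$ have order greater than $Q$, let $J_1=\lceil\Lambda^4\rceil$ and let $D\ge1$. If $\HH(X+u^{2^j}X')\le\HH(X)+D$ for all $0\le j<J_1$, then
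$$
\min\{\HH(X),\,L-\HH(X)\}\ll\Lambda^7D.
$$
\end{lemma}

\begin{proof}
Let $\sX=(u^kX\mid k)$, where the label $k$ is uniform on $\{1,\ldots,2^{J_1}\}$ and independent of $X$. Expanding the difference of two labels in binary and using~\eqref{eq:tri}, we get $d(\sX)\le J_1D$. (For equal labels, write $0=1-1$.) Apply Lemma~\ref{lem:polar} with $J=\lceil20\Lambda\rceil$, so that $2^J\ge L^{13}$. If $\Xi=\{0\}$, then $L-\HH(X)\ll\Lambda^7D$.

Otherwise take a nonzero $\xi\in\Xi$. The source $\sY$ is built from at most $2^{2J^3}$ independent labels. Adding $1$ to all of them dilates $Y-Y'$ by $u$, and changes their joint law by at most $2^{2J^3-J_1}\le L^{-20}$ in total variation. Hence $\phi(\xi u^j)\ge1-3L^{-12}$ for $0\le j\le Q$. By Lemma~\ref{lem:orbit},
$$
L^{-2}\,\PP(Y\ne Y')\le\sum_{j=0}^Q\EE\left|1-\ep\left(\xi u^j(Y-Y')\right)\right|^2\ll L^{-8}.
$$
Fano's inequality gives $h(\sY)=\HH(Y\mid Y',W)\le2$, and so $\HH(X)\ll\Lambda^7D$.
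\end{proof}

\subsection{Recovering a chain from a sample}

Let $0<\eta\le\Lambda^{-2}$ and $q=\lceil\eta^{-10}\rceil$. Sums, intersections and dilates of chains are taken termwise, and are again chains. Define
$$
\ell(\cV)=\frac1q\sum_{i\ge0}\left(1-\frac1q\right)^i\log|\cV_i|,\qquad\rho(\cU,\cV)=\ell(\cU+\cV)-\ell(\cU\cap\cV).
$$
Counting the representations of a sum shows that
\begin{gather*}
|\cU_i+\cV_i|\,|\cU_i\cap\cV_i|\le|\cU_{i+1}|\,|\cV_{i+1}|,\\
|\cU_i|\,|\cV_i|\le|\cU_i+\cV_i|\,|\cU_{i+1}\cap\cV_{i+1}|.
\end{gather*}
Shifting a chain by one step multiplies $\ell$ by at most $1+2/q$. So $\ell$ behaves like the dimension of a vector space:
\begin{equation}\label{eq:mod}
\ell(\cU+\cV)+\ell(\cU\cap\cV)=(1+O(1/q))\,(\ell(\cU)+\ell(\cV)).
\end{equation}

Let $\cT$ be a chain depending on a random variable $\sigma$. Let $\sigma_1,\ldots,\sigma_q$ be independent copies of $\sigma$, with corresponding chains $\cT^{(1)},\ldots,\cT^{(q)}$. For each $0<\lambda<1$ let $\cV^\lambda$ be a chain that maximizes
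\begin{equation}\label{eq:F}
F_\lambda(\cV)=\frac1q\sum_{c=1}^q\ell(\cV\cap\cT^{(c)})-\lambda\ell(\cV).
\end{equation}
A maximizer exists by compactness, and we allow any rule that selects one as a function of $\sigma_1,\ldots,\sigma_q$. The proof below uses the principle that stability implies generalization, due to Bousquet and Elisseeff~\cite{BE}.

\begin{lemma}\label{lem:sample}
Suppose that $v_0=\EE\,\ell(\cT^{(1)}\cap\cdots\cap\cT^{(q)})\ge1$. Then there are $\lambda$ and a nonrandom chain $\cW$ such that $\ell(\cW)\ge v_0/3$,
$$
\EE\,\ell(\cW\cap\cT)\ge(1-\eta)\ell(\cW)\mand\EE\,\rho(\cV^\lambda,\cW)\ll\eta\,\ell(\cW).
$$
\end{lemma}

\begin{proof}
Let $\cW^\lambda$ maximize $\bar F_\lambda(\cV)=\EE\,\ell(\cV\cap\cT)-\lambda\ell(\cV)$. Denote the maxima of $F_\lambda$ and $\bar F_\lambda$ by $G(\lambda)$ and $\bar G(\lambda)$. These are convex in $\lambda$, with subgradients $-\ell(\cV^\lambda)$ and $-\ell(\cW^\lambda)$. Hence
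$$
w(\lambda)=\EE\,\ell(\cV^\lambda)+\ell(\cW^\lambda)
$$
is nonincreasing. Comparing $\cV^\lambda$ with $\bigcap_c\cT^{(c)}$ in~\eqref{eq:F} gives $\ell(\cV^\lambda)\ge\ell(\bigcap_c\cT^{(c)})$. So $1\le v_0\le w(\lambda)\le2L$.

For $\tau\le\eta/4$, the mean of $\log(w(\lambda-\tau)/w(\lambda+\tau))$ over $\lambda\in[1-\eta,1-\eta/2]$ is $O(\tau\Lambda/\eta)$. We can thus fix $\lambda$ in this interval so that, with $w=w(\lambda)$,
$$
w(\lambda-\tau)-w(\lambda+\tau)\le\tau\eta^{-2}w\qquad\text{for }\tau\in\{\eta^3,\eta^6\}.
$$
Write $\nabla_\tau G=G(\lambda-\tau)+G(\lambda+\tau)-2G(\lambda)\ge0$. For these two values of $\tau$ we get
\begin{equation}\label{eq:flat}
\EE\,\nabla_\tau G+\nabla_\tau\bar G\le\tau^2\eta^{-2}w.
\end{equation}

Since $(\cU+\cV)\cap\cT\supseteq(\cU\cap\cT)+(\cV\cap\cT)$, it follows from~\eqref{eq:mod} that
$$
F_\lambda(\cU+\cV)+F_\lambda(\cU\cap\cV)\ge F_\lambda(\cU)+F_\lambda(\cV)-O\left(\frac{\ell(\cU)+\ell(\cV)}q\right).
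$$
Also $F_{\lambda-\tau}(\cU+\cV)\le G(\lambda-\tau)$ and $F_{\lambda+\tau}(\cU\cap\cV)\le G(\lambda+\tau)$. Hence any two chains satisfy
\begin{equation}\label{eq:uniq}
\begin{split}
\tau\rho(\cU,\cV)\le\nabla_\tau G&+2G(\lambda)-F_\lambda(\cU)-F_\lambda(\cV)\\
&+O\left((\ell(\cU)+\ell(\cV))/q\right).
\end{split}
\end{equation}
The same holds with $\bar F$ and $\bar G$.

Let $\cV=\cV^\lambda$, and let $\cV'$ be the chain selected after $\sigma_c$ is replaced by a fresh copy. Only one term of~\eqref{eq:F} changes, so $G(\lambda)-F_\lambda(\cV')\le(\ell(\cV)+\ell(\cV'))/q$. Taking $\tau=\eta^6$ in~\eqref{eq:flat} and~\eqref{eq:uniq}, we obtain $\EE\,\rho(\cV,\cV')\ll\eta^4w$. Applying~\eqref{eq:mod} to $\cV\cap\cT^{(c)}$ and $\cV\cap\cV'$ gives
$$
\ell(\cV\cap\cT^{(c)})\le\ell(\cV'\cap\cT^{(c)})+\rho(\cV,\cV')+O(\ell(\cV)/q).
$$
The chain $\cV'$ has the law of $\cV$ and is independent of $\cT^{(c)}$. Taking expectations and averaging over $c$, we find
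$$
\bar G(\lambda)\le\EE\,G(\lambda)\le\EE\,\bar F_\lambda(\cV)+O(\eta^4w).
$$

Now put $\cW=\cW^\lambda$. The version of~\eqref{eq:uniq} for $\bar F$, with $\tau=\eta^3$, gives $\EE\,\rho(\cV,\cW)\ll\eta w$. Since $|\ell(\cV)-\ell(\cW)|\le\rho(\cV,\cW)$, this implies $v_0\le w\le3\ell(\cW)$. Finally, $\bar F_\lambda(\cW)\ge0$ by comparison with the zero chain, and $\lambda\ge1-\eta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:core}}

Assume that $1\le\kappa\le L^{-\eps}\log H$. In particular, $\log H\ge L^\eps$. Put $\eta=\delta\Lambda^{-12}$, $q=\lceil\eta^{-10}\rceil$ and
$$
I=\left\lfloor\frac{\eps\Lambda}{2\log q}\right\rfloor,\qquad K=e^{4\Lambda/I},\qquad J_0=\lceil q\Lambda\rceil.
$$
As $K\le q^{9/\eps}$, we can choose $C=C(\eps,A)$ so that $J\ge\Lambda^2qKJ_0^3$. We use sample sizes $n=J^4q^i$ with $0\le i\le I$. Since $q^I\le L^{\eps/2}$, all of them satisfy
\begin{equation}\label{eq:budget}
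\Lambda^4qn\kappa=o(\log H).
\end{equation}

\subsection{Entropy along a line}
Let $(R_t,Y_t)$, $1\le t\le n$, be independent copies of $(R,Y)$, and set
$$
E=(R_t-R_1)_{t\le n},\qquad\vy=\left(g^{R_1-R_t}Y_t\right)_{t\le n}\in\F_p^n,\qquad X=g^{R_1}.
$$
For $\vb\in\{0,\ldots,2^J\}^n$, the coordinates of $\vy+X\vb$ are $g^{R_1-R_t}(Y_t+b_tg^{R_t})$. Lemma~\ref{lem:ent}\,(ii) therefore gives
\begin{equation}\label{eq:hide}
\HH(R_1\mid E,\ \vy+X\vb)\ge\log H-2n\kappa.
\end{equation}

Let $U$ be uniform on $\F_p$ and independent of everything else. For a subspace $V\subseteq\F_p^n$ define
$$
v(\vb,V)=\HH(U\mid E,\ \vy+U\vb\bmod V).
$$
This is nondecreasing in $V$. We claim that
\begin{equation}\label{eq:vlow}
v(\vb,V)\ge\log H-4n\kappa\ge\tfrac12\log H.
\end{equation}
It suffices to treat $V=\{0\}$. We condition on $X$ and replace $U$ by $U+X$, which is also uniform and independent of the sample. This gives
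\begin{align*}
v(\vb,\{0\})&\ge\HH(U\mid E,\ \vy+(U+X)\vb,\ X)\\
&\ge\HH(U\mid E,\ \vy+(U+X)\vb)-\II(X;E,\ \vy+X\vb).
\end{align*}
The first term in the last line is at least $\HH(U\mid E,\vy,U+X)=\HH(X\mid E,\vy)$. Since $X$ and $R_1$ determine each other, \eqref{eq:vlow} follows from~\eqref{eq:hide}.

For $0\le k\le J$, a random vector has \emph{scale} $k$ if its coordinates are independent, each being a sum of $2^k$ independent uniform bits. The sum of two independent vectors of scale $k$ has scale $k+1$. For $0\le i\le I$ and $0\le j,k\le J$ put
$$
v(i,j,k)=\EE\,v(\vb,V).
$$
Here $n=J^4q^i$, the vector $\vb$ has scale $k$, and $V$ is spanned by $j$ vectors of each scale $0,\ldots,J$. All these vectors are independent of each other and of the sample. Clearly $v(i,j,k)$ is nondecreasing in $j$. Discarding coordinates shows that it is nonincreasing in $i$. We also have
\begin{equation}\label{eq:vup}
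v(i,j,k)\le(1-\delta/2)L.
\end{equation}

To prove~\eqref{eq:vup}, let $\Phi(V)=\HH(\vy\mid E,\ \vy\bmod V)$. A vector is determined by its class modulo $V$ and by $\dim V$ suitable coordinates, so $0\le\Phi(V)\le(1-\delta)L\dim V$. If $\vb\notin V$, then $v(\vb,V)=\Phi(V+\F_p\vb)-\Phi(V)$. Adjoin to $V$, one at a time, $J^3$ independent vectors of scale $k$. Each lies in the current span with probability at most $2^{2J^3-n}\le1/L$. So each raises $\EE\,\Phi$ by at least $v(i,j,k)-1$. Hence
$$
J^3(v(i,j,k)-1)\le(1-\delta)L\,(J^3+J^2+J),
$$
which gives~\eqref{eq:vup}.

\subsection{An approximate subgroup}
For $i<I$ and $j,k<J$ write
$$
v=v(i,j,k),\qquad v^+=v(i,j+1,k),\qquad v^*=v(i,j,k+1).
$$
Let $(\vb',U')$ be an independent copy of $(\vb,U)$, and let $\HH'$ denote entropy conditional on
$$
\Theta'=(E,\ V,\ \vb,\ \vb',\ \vy+U\vb+U'\vb'\bmod V).
$$
From the definitions,
\begin{equation}\label{eq:three}
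\begin{gathered}
\HH'(U\mid U')=v,\qquad\HH'(U\mid U-U')=v^*,\\
\HH'(U)=\HH'(U')=\EE\,v(\vb,V+\F_p\vb')\le v^+.
\end{gathered}
\end{equation}
In particular $v^*\le v^+$. Hence the three quantities
$$
\log\frac v{v(i+1,j,k)},\qquad\log\frac{v^+}v,\qquad\log\frac{v^+}{v^*}
$$
are nonnegative. All values $v(i,j,k)$ lie in $[1,L]$. By telescoping, the means of these quantities over $i,j,k$ are at most $\Lambda/I$, $\Lambda/J$ and $2\Lambda/J$. By Markov's inequality we can fix $i,j,k$ with
\begin{equation}\label{eq:stat}
v\le K\,v(i+1,j,k)\mand(v^+-v)+(v^+-v^*)\ll v\Lambda/J.
\end{equation}

We now argue as in the entropy Balog--Szemer\'edi--Gowers lemma of~\cite{Tao}. Let $U_1,U_2$ be conditionally independent copies of $U$ given $(\Theta',U')$. Submodularity gives
$$
\HH'(U_1,U_2,U')+\HH'(U_1-U_2)\le\HH'(U_1,U_2)+\HH'(U_1-U',U_2-U').
$$
By~\eqref{eq:three}, the first term is at least $3v$, and $\HH'(U-U')\le v+v^+-v^*$. So~\eqref{eq:stat} yields
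\begin{equation}\label{eq:doub}
\HH(U_1-U_2\mid\Theta',U')\le v+O(v\Lambda/J).
\end{equation}

The law of $U$ given $(\Theta',U')$ is its law given
$$
\Theta=(E,\ V,\ \vb,\ \vy+U\vb\bmod V).
$$
Changing the last entry of $\Theta$ by a multiple of $\vb$ merely translates this law. So it is a translate of a law that depends only on
$$
\omega=(E,\ V,\ \vb,\ \vy\bmod(V+\F_p\vb)).
$$
Note that $\omega$ is a function of $\Theta$, and that~\eqref{eq:hide} gives
\begin{equation}\label{eq:hide2}
\HH(R_1\mid\omega)\ge\log H-2n\kappa.
\end{equation}

Apply Lemma~\ref{lem:chain}, with parameter $J_0$, to each of these laws. We obtain chains $\cT(\omega)$ and a variable $Z$, drawn independently of everything else given $\omega$. By~\eqref{eq:doub}, the error terms in that lemma have mean $O(\theta)$, where $\theta=J_0^3(1+v\Lambda/J)$. The choice of $J$, together with~\eqref{eq:vlow} and~\eqref{eq:stat}, shows that
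\begin{equation}\label{eq:theta}
q\theta=o(v(i+1,j,k)).
\end{equation}
In particular $\theta=o(\delta L)$. Recalling~\eqref{eq:vup}, we get
\begin{equation}\label{eq:T}
\EE\log|\cT_{J_0}(\omega)|\le(1-\delta/3)L,\qquad\HH(U+Z\mid\Theta)-\HH(Z\mid\omega)\ll\theta.
\end{equation}

\subsection{Independent copies have a large intersection}
Let $\sigma=(R_1,\omega)$ and $\cT=g^{-R_1}\cT(\omega)$. We claim that $q$ independent copies of this random chain satisfy
\begin{equation}\label{eq:common}
\EE\log\left|\cT^{(1)}_0\cap\cdots\cap\cT^{(q)}_0\right|\ge\tfrac14\log H.
\end{equation}

Take the system of $qn$ samples that defines $v(i+1,j,k)$, with its data $E$, $\vy$, $\vb$, $V$, $U$, and cut it into $q$ blocks of length $n$. The blocks give independent copies $\sigma_c=(R^{(c)},\omega_c)$ of $\sigma$, where $R^{(c)}$ is the first exponent in block $c$. Let $V_c$ be the projection of $V$ to block $c$, and put
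$$
\Theta^*=\left(E,\ (V_c)_{c\le q},\ \vb,\ \vy+U\vb\bmod(V_1\oplus\cdots\oplus V_q)\right).
$$
Since $V\subseteq V_1\oplus\cdots\oplus V_q$, we have $\HH(U\mid\Theta^*)\ge v(i+1,j,k)$.

The element $\gamma_c=g^{R^{(c)}-R^{(1)}}$ is determined by $E$. Multiplying block $c$ by $\gamma_c$, we extract from $\Theta^*$ a variable $\Theta_c$ such that $(\Theta_c,\gamma_cU)$ has the law of $(\Theta,U)$ and $\Theta_c$ determines $\omega_c$. Draw copies $Z_c$ of $Z$, independently given the $\omega_c$. By~\eqref{eq:MI} and~\eqref{eq:T},
\begin{align*}
\II\left(U;(\gamma_cU+Z_c)_{c\le q}\mid\Theta^*\right)&\le\sum_{c=1}^q\left(\HH(\gamma_cU+Z_c\mid\Theta_c)-\HH(Z_c\mid\omega_c)\right)\\
&\ll q\theta.
\end{align*}
Given $\Theta^*$ and all the $\gamma_cU+Z_c$, any two possible values of $U$ differ by an element of $\bigcap_c\gamma_c^{-1}\cT_0(\omega_c)$. This set is a dilate of the one in~\eqref{eq:common}. So the left hand side of~\eqref{eq:common} is at least $v(i+1,j,k)-O(q\theta)$, and the claim follows from~\eqref{eq:vlow} and~\eqref{eq:theta}.

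\subsection{An almost invariant chain}
The chains $g^{R^{(1)}}\cT^{(c)}$ depend only on
$$
\Sigma=\left(R^{(c)}-R^{(1)},\ \omega_c\right)_{c\le q}.
$$
As $\ell$ is invariant under dilation, we may select the maximizers of~\eqref{eq:F} in the form $\cV^\lambda=g^{-R^{(1)}}\cU^\lambda(\Sigma)$. By~\eqref{eq:common} and Lemma~\ref{lem:sample} there are $\lambda$ and a chain $\cW$ with
\begin{equation}\label{eq:W}
\ell(\cW)\gg L^\eps,\qquad\EE\,\ell(\cW\cap\cT)\ge(1-\eta)\ell(\cW),
\end{equation}
and $\EE\,\rho(\cU^\lambda(\Sigma),g^{R^{(1)}}\cW)\ll\eta\,\ell(\cW)$.

By~\eqref{eq:hide2} and Lemma~\ref{lem:ent}\,(ii), we have $\HH(R^{(1)}\mid\Sigma)\ge\log H-4qn\kappa$. As in the method of Croot and Sisask~\cite{CS}, one sample must then serve many exponents. Precisely, Markov's inequality and Lemma~\ref{lem:ent}\,(i) give one chain $\cU$ and a set $\cR\subseteq\{1,\ldots,H\}$ with $|\cR|\ge\frac14e^{-8qn\kappa}H$, such that
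$$
\rho(\cU,g^r\cW)\ll\eta\,\ell(\cW),\qquad r\in\cR.
$$
Ruzsa's triangle inequality for symmetric sets, applied termwise, gives
$$
\ell(g^r\cW+g^{r'}\cW)+\ell(\cU)\le\ell(g^r\cW+\cU)+\ell(g^{r'}\cW+\cU).
$$
Hence $\ell(\cW+g^r\cW)-\ell(\cW)\ll\eta\,\ell(\cW)$ for all $r\in\cR-\cR$.

Let $J_1=\lceil\Lambda^4\rceil$. By Lemma~\ref{lem:dyadic} and~\eqref{eq:budget}, at least $H^{1/2}>Q^2$ integers $0\le r<H$ satisfy $2^tr\in\cR-\cR$ for all $0\le t<J_1$. At most $Q^2$ elements of $\F_p^*$ have order at most $Q$. So for one such $r$ the order of $u=g^r$ exceeds $Q$. For $s\ge0$ put
$$
D_s=1+\sum_{t<J_1}\left(\log|\cW_s+u^{2^t}\cW_s|-\log|\cW_s|\right).
$$
The average of $D_s$, with the weights that define $\ell$, is $O(\Lambda^4\eta\,\ell(\cW))$.

Call $s$ \emph{good} if $\log|\cW_s|\le(1-\delta/6)L$. The indices $s>J_0$ contribute at most $1$ to $\ell(\cW)$. If $s\le J_0$ is not good, then~\eqref{eq:T} gives
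$$
\log|\cW_s|-\EE\log|\cW_s\cap\cT_s|\ge\frac\delta6\log|\cW_s|.
$$
By~\eqref{eq:W}, such indices contribute at most $6\eta\delta^{-1}\ell(\cW)$ to $\ell(\cW)$. Thus the good indices contribute at least $\ell(\cW)/2$, and one of them satisfies
$$
1\le D_s\ll\Lambda^4\eta\log|\cW_s|.
$$
Applying Lemma~\ref{lem:rigid} to the uniform distribution on this $\cW_s$, we get
$$
0<\frac\delta6\log|\cW_s|\le\min\{\log|\cW_s|,\,L-\log|\cW_s|\}\ll\Lambda^{11}\eta\log|\cW_s|.
$$
Since $\eta=\delta\Lambda^{-12}$, this is a contradiction.

\section{Proof of Theorem~\ref{thm:T}}

Write $T_m(\cH)=H^{2m}e^{-s}$. Let $(R_1,\ldots,R_{2m})$ be the exponents of a uniformly random solution, so that this tuple has entropy $2m\log H-s$. For $0\le j\le m$, the sum $S_j=g^{R_1}+\cdots+g^{R_j}$ is a function of $R_{\le j}$ and also of $R_{>j}$. Hence
$$
\HH(S_j)\le\II(R_{\le j};R_{>j})\le s.
$$
The chain rule, applied in both directions, gives
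$$
\sum_{j=1}^m\left(2\log H-\HH(R_j\mid R_{<j})-\HH(R_j\mid R_{>j})\right)\le2s.
$$
So for some $j$ the pair $(R,Y)=(R_j,S_{j-1})$ satisfies $\HH(Y)\le s$ and
$$
\HH(R\mid Y+bg^R)\ge\log H-2s/m,\qquad b=0,1.
$$

Let $J$ be given by Theorem~\ref{thm:core} with $\eps/2$ in place of $\eps$ and with $A=1$. Take conditionally independent copies $Y_0,\ldots,Y_J$ of $Y$ given $R$, and put $Y^*=\sum_i2^iY_i$. Then $\HH(Y^*)\le(J+1)s$. If $0\le b\le2^J$ has binary digits $b_i$, then $Y^*+bg^R=\sum_i2^i(Y_i+b_ig^R)$. By~\eqref{eq:MI},
$$
\HH(R\mid Y^*+bg^R)\ge\log H-2(J+2)s/m.
$$
If $s\le L/(2J+2)$, then Theorem~\ref{thm:core} applies and gives
$$
\max\{1,\,2(J+2)s/m\}>L^{-\eps/2}\log H\ge1,
$$
so that $s\ge mL^{-\eps}\log H$. Otherwise $s\ge L/\Lambda^C$ for a suitable $C=C(\eps)$. In both cases the desired bound follows.

\section{Proofs of Theorem~\ref{thm:S} and Corollary~\ref{cor:int}}

Let $C_1$ be given by Theorem~\ref{thm:T} with $\eps/2$ in place of $\eps$. Put $A=C_1+1$ and $\delta=\Lambda^{-A}$, and let $J$ be given by Theorem~\ref{thm:core} with parameters $\eps/4$ and $A$. Choose $C$ with $\Lambda^C\ge200J/\delta$, and set
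$$
\beta=\log(1/\Delta)=\min\{\Lambda^{-C}\log N,\ L^{-1/2-\eps}\log H\}.
$$
The theorem is trivial if $\beta<1$. We assume that $\beta\ge1$ and $S_a(\cN,\cH)\ge e^{-\beta}NH$, and derive a contradiction. Put
$$
k_0=\left\lceil\frac{L^{1+\eps/3}}{\log H}\right\rceil,\quad k_1=(J+1)k_0,\quad t=\lceil\beta L^{3\eps/4}\rceil,\quad k=2tk_1.
$$
Then
\begin{equation}\label{eq:k}
k_1\ll JL^{1/2},\quad k_1\log H\ll JL^{1+\eps/3},\quad\beta k\ll JL^{-11\eps/12}\log H.
\end{equation}
The last bound is where the exponent $1/2$ is needed.

\subsection{Long sums often fall in a small set}
Let $\psi(\xi)=S_{a\xi}(\cH)/H$ and
$$
\cS=\left\{\xi\in\F_p:\ |\psi(\xi)|\ge\exp(-L^{-3\eps/4}\log H)\right\}.
$$
We have $\sum_\xi|\psi(\xi)|^{2m}=pT_m(\cH)H^{-2m}$. Theorem~\ref{thm:T} with $m=\lceil L^{1+\eps/2}/\log H\rceil$ gives
$$
|\cS|\le p^{1-1/\Lambda^{C_1}}\exp(4L^{1-\eps/4})\le p^{1-8\delta}.
$$

Let $N_1=\lfloor\exp(\Lambda^C\beta)\rfloor\le N$ and $M=\lfloor H^{1/2}\rfloor$. We cover $\cN$ by at most $2N/N_1$ intervals of $N_1$ integers. On one of them, say $\cN_1$, the mean of $|\psi(n)|$ is at least $e^{-\beta}/2$. Put
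$$
\Omega=\cN_1\times\{1,\ldots,M\},\qquad z(n,r)=ng^r,
$$
and note that $|\Omega|\le H$. Since $|\psi(ng^r)-\psi(n)|\le2M/H$, the mean of $|\psi\circ z|$ on $\Omega$ is at least $e^{-3\beta}$.

Let $\omega_1,\ldots,\omega_k$ be independent and uniform on $\Omega$. Let $S=\sum_iz(\omega_i)$, and let $S'$ be an independent copy of $S$. With $y=a(x-x')$, where $x,x'$ are independent and uniform on $\cH$, H\"older's inequality gives
$$
\EE|\psi(S-S')|^2=\EE_y\left|\EE_{\omega_1}\ep(yz(\omega_1))\right|^{2k}\ge\left(\EE|\psi(z(\omega_1))|^2\right)^{2k}\ge e^{-12\beta k}.
$$
By~\eqref{eq:k}, it follows that $\PP(S-S'\in\cS)\ge e^{-13\beta k}$. Hence $\PP(S\in\cS+s')\ge e^{-13\beta k}$ for some $s'\in\F_p$.

\subsection{Passing to independent summands}
We use the conditioning device known as correlation rounding, see~\cite{RT}. Condition on the event $S\in\cS+s'$. The $\omega_i$ remain exchangeable, so the numbers
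$$
\pi_j=\log|\Omega|-\HH(\omega_{j+1}\mid\omega_1,\ldots,\omega_j),\qquad0\le j<k,
$$
are nonnegative and nondecreasing. Their sum is at most $13\beta k$. Hence $\pi_{tk_1}\le26\beta$, and there is $j\le(t-1)k_1$ with $\pi_{j+k_1}-\pi_j\le26L^{-3\eps/4}$.

Let $w=(\omega_1,\ldots,\omega_j)$. Given $w$, let $\nu_w$ be the law of $\omega_{j+1}$ and $P_w$ the law of the block $(\omega_{j+1},\ldots,\omega_{j+k_1})$. Then
$$
\EE\,\DD(P_w\,\|\,\nu_w^{\otimes k_1})=\sum_{i<k_1}(\pi_{j+i}-\pi_j)\le26k_1L^{-3\eps/4}.
$$
The mutual information between the block and all the other $\omega_i$ is at most $13\beta k$. Given the other $\omega_i$, the sum of $z$ over the block lies in a translate of $\cS$. So this sum has entropy at most $(1-8\delta)L+13\beta k$.

By Lemma~\ref{lem:Marton}, the block can be coupled with a tuple of conditional law $\nu_w^{\otimes k_1}$ so that on average $O(k_1L^{-3\eps/8})$ coordinates differ. By~\eqref{eq:k}, the entropy of the new tuple given the block is at most
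$$
k_1\log2+O(k_1L^{-3\eps/8}\log H)=o(\delta L).
$$
Thus the sum of $z$ over $k_1$ independent samples from $\nu_w$ has entropy at most $(1-7\delta)L$ on average over $w$. It is then at most $(1-2\delta)L$ with probability at least $5\delta$. Since $\pi_j\le26\beta$, Markov's inequality gives a measure $\nu=\nu_w$ with
\begin{equation}\label{eq:nu}
\HH(\nu)\ge\log|\Omega|-26\beta/\delta,\qquad\HH(Z_1+\cdots+Z_{k_1})\le(1-2\delta)L.
\end{equation}
Here the $Z_i$ are the values of $z$ at independent samples from $\nu$.

\subsection{Applying Theorem~\ref{thm:core}}
Let $Y_0=Z_1+\cdots+Z_{k_0}$, and put
$$
\varphi(n,r)=\DD\left(Y_0+ng^r\,\|\,Y_0+Z_{k_0+1}\right).
$$
The mean of $\varphi$ under $\nu$ is $\HH(Y_0+Z_{k_0+1})-\HH(Y_0)$, which is at most $L/k_0$ by~\eqref{eq:KV}. By~\eqref{eq:nu} and Lemma~\ref{lem:ent}\,(i), the set $\cP=\{\varphi\le2L/k_0\}$ has density at least $\alpha=\frac14e^{-52\beta/\delta}$ in $\Omega$.

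For at least $\alpha M/2$ values of $r$, the set $\{n:(n,r)\in\cP\}$ has density at least $\alpha/2$ in $\cN_1$. The choice of $C$ ensures that $(\alpha/8)^{J+1}N_1\ge2$. So for each such $r$, Lemma~\ref{lem:dyadic} gives an integer $1\le D<N_1$ and integers $n_i(r)$ with
$$
(n_i(r),r)\in\cP\mand(n_i(r)+2^iD,r)\in\cP,\qquad0\le i\le J.
$$
The same $D$ occurs for a set $\cR$ of at least $\alpha M/(2N_1)$ values of $r$.

Let $R$ be uniform on $\cR$. Take copies $Y_0,\ldots,Y_J$ of $Y_0$, independent of each other and of $R$, and put
$$
Y=D^{-1}\sum_{i=0}^J\left(Y_i+n_i(R)g^R\right).
$$
If $0\le b\le2^J$ has binary digits $b_i$, then
$$
D(Y+bg^R)=\sum_{i=0}^J\left(Y_i+(n_i(R)+b_i2^iD)g^R\right).
$$
The mutual information between $R$ and the $i$-th summand is at most $\EE\,\varphi(n_i(R)+b_i2^iD,R)\le2L/k_0$. Hence~\eqref{eq:MI} gives
$$
\II(R;Y+bg^R)\ll JL^{-\eps/3}\log H.
$$
Also $\log M-\HH(R)\ll\Lambda^C\beta\le L^{-\eps/3}\log H$, and by~\eqref{eq:nu},
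$$
\HH(Y)=\HH(Y\mid R)+\II(R;Y)\le(1-\delta)L.
$$
So the hypotheses of Theorem~\ref{thm:core} hold with $M$ in place of $H$ and with $\kappa=L^{-\eps/4}\log M$. Its conclusion is $\kappa>L^{-\eps/4}\log M$. This contradiction proves Theorem~\ref{thm:S}.

For Corollary~\ref{cor:int}, let $x_0$ be the midpoint of the interval. The Fej\'er kernel $\sum_{|n|<N}(1-|n|/N)\ep(ny)$ is nonnegative, and is $\gg N$ for $|y|\le p/(2N)$. Summing it over $y=ax-x_0$ with $x\in\cH$, we see that the required count is $O(S_a(\cN,\cH)/N)$, where $\cN=\{0,\ldots,N-1\}$. It remains to apply Theorem~\ref{thm:S}.

\end{document}
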